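\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title[Chord diagrams on closed surfaces]{Chord Diagrams on Closed Surfaces:\\ the Torus has no Universal Vassiliev Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen, Mattes and Reshetikhin constructed a universal Vassiliev invariant
for links in $\Sigma\times[0,1]$ when the surface $\Sigma$ has boundary, and
expected one to exist for closed surfaces. We show that none exists for the
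torus: in every degree $n\geq 11$ there are weight systems that do not come
from link invariants. The same holds in every oriented 3-manifold containing
an incompressible torus.

On every closed surface of positive genus we recover the universal invariant,
and the resulting deformation quantization, after dividing by the chord
diagrams that carry a finite index subgroup of the fundamental group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Finite type invariants of links in $\R^3$ are governed by chord diagrams. By
Kontsevich's theorem, every weight system is the symbol of an invariant
\cite{Kon}, \cite{BN}. Equivalently, there is a universal Vassiliev invariant.

In \cite{AMR1} Andersen, Mattes and Reshetikhin introduced the Poisson algebra
$ch(\Sigma)$ of chord diagrams on an oriented surface. In \cite{AMR2} they
constructed a universal invariant of links in $\Sigma\times[0,1]$ for compact
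$\Sigma$ with nonempty boundary, and deduced that stacking of links quantizes
$ch(\Sigma)$. They expected such an invariant for closed surfaces too. A
construction was announced in the preprint \cite{AM}, but Kohno later posed
the construction as an open problem \cite[Problem 3.23]{Oht}.

In this paper we show that the boundary hypothesis cannot be removed. For the
torus and every $n\geq 11$ we construct a weight system of degree $n$ on
six-component diagrams which is not the symbol of any invariant of links,
framed or unframed (theorem \ref{torus}). So Kohno's problem has no solution
in genus one, and the main claim of \cite{AM} fails there. The obstruction is
a count of triple points which appear when three of the components slide over
the other three. It persists in every oriented 3-manifold with an
incompressible torus, for instance in the exterior of any nontrivial knot
(theorem \ref{toroidal}).

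We then show where the failure is located. Call a chord diagram filling if one
of its connected components carries a finite index subgroup of
$\pi_1(\Sigma)$. Modulo filling diagrams, the universal invariant and the star
product of \cite{AMR2} exist on every closed surface of genus $g\geq1$
(theorem \ref{positive}). In particular all weight systems of degree at most
$2g-2$ come from invariants. We do not decide whether filling diagrams are
obstructed when $g\geq 2$.

Universal invariants are also known for $\R P^2\times[0,1]$ and
$S^1\times S^2$, for suitably defined spaces of diagrams \cite{Lie}, and for
braids on closed surfaces \cite{GP}. The elliptic constructions of \cite{Koh}
and \cite{Hum} give invariants of links in the thickened torus with targets
other than $ch(\Sigma)$. Vassiliev \cite{Vas} described the obstructions to
integrating a weight system in a general 3-manifold, and showed that they can
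be nonzero, for example in $S^1\times S^2$. For the present state of
quantization on surfaces with boundary see \cite{Pul}.

Our weight systems are modelled on invariants which are polynomial in linking
numbers and linear in Milnor's triple linking numbers. Such invariants of
links in $S^3$ were written down by Lin \cite{Lin}, following Mellor and
Thurston \cite{MT}. Formula (\ref{P}) below adapts Gauss diagram formulas for
triple linking numbers as in \cite{Pol}. Coverings were used in this subject
by Lieberum \cite{Lie}.

\section{Links and chord diagrams}

\subsection{Filtration}

Let $M$ be an oriented 3-manifold and $L(M)$ the complex vector space spanned
by isotopy classes of oriented links in $M$. For a singular link $S$ with $n$
double points, $\nabla S\in L(M)$ is the alternating sum of its $2^n$
resolutions. These elements span the subspace $L_n(M)$, and we put
$L_{Gr}(M)=\bigoplus_n L_n(M)/L_{n+1}(M)$.

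\subsection{Chord diagrams}

A chord diagram in $M$ is a finite union of oriented circles with chords,
together with a homotopy class of maps to $M$. We may assume that the chords
are mapped to points. A singular link $S$ determines a diagram $D(S)$.

Let $ch(M)=\bigoplus_n ch^{(n)}(M)$ be the span of all diagrams, graded by the
number of chords, modulo the following relations.

\begin{description}
\item[4T] Suppose three short arcs $a,b,c$ of a diagram pass through one point
of $M$. Add the chords $ab$ and $ac$, and let $D_{a;bc}$ be the diagram in
which $ab$ comes first along $a$ minus the diagram in which $ac$ comes first.
Then $D_{a;bc}=D_{b;ca}$.
\item[1T] A diagram is zero if some chord cuts off a null-homotopic loop
without other chord endpoints.
\end{description}

The rule $D(S)\mapsto\nabla S$ defines a graded surjection
\[
\lambda:ch(M)\longrightarrow L_{Gr}(M).
\]
For $M=\Sigma\times[0,1]$ we write $L(\Sigma)$, $ch(\Sigma)$ and so on. In this
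case $L(\Sigma)$ is a filtered algebra under stacking, and $\lambda$ is a
homomorphism of Poisson algebras \cite[section 3.2]{AMR2}.

\subsection{Universal invariants}

\begin{definition}
A \emph{weight system} of degree $n$ is a linear form $w$ on $ch^{(n)}(M)$. It
is \emph{integrable} if there is a link invariant $v$ with
$v(\nabla S)=w(D(S))$ for all $S$ with $n$ double points. We then call $w$ the
\emph{symbol} of $v$. A \emph{universal Vassiliev invariant} is a linear map
$Z:L(M)\to\prod_n ch^{(n)}(M)$ with
$Z(\nabla S)=D(S)+(\text{terms of higher degree})$ for all $S$.
\end{definition}

The integrable weight systems are exactly those which vanish on
$\ker\lambda$. If a universal invariant $Z$ exists, then $w$ is the symbol of
$w\circ Z$, so every weight system is integrable.

For framed links, as in \cite{AMR2}, one omits 1T. Our weight systems satisfy
1T, so they are weight systems in both conventions, and we will show that they
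are not integrable in either.

\section{Weight systems on the torus}

Let $T=\R^2/\Z^2$. Fix integers $t_1<\dots<t_6$ and put
\[
\alpha_i=(1,t_i)\in\Z^2=\pi_1(T),\qquad \omega_{ij}=t_j-t_i .
\]

\subsection{Admissible families}

Let $R$ be the complex polynomial ring in the variables $l_{ij}=l_{ji}$, where
$1\le i\neq j\le 6$. They play the role of linking numbers. Put
$s_{ij}=l_{ij}/\omega_{ij}=-s_{ji}$, and let $e_1,\dots,e_6$ be the standard
basis of $\C^6$. For distinct $i,j,k$ set
\[
q_{ijk}=s_{ij}s_{jk}+s_{jk}s_{ki}+s_{ki}s_{ij},\qquad
b_{ijk}=\omega_{jk}e_i+\omega_{ki}e_j+\omega_{ij}e_k .
\]
Then $q$ is symmetric and $b$ is antisymmetric in the indices.

\begin{definition}
An \emph{admissible family} of degree $d$ is a family of homogeneous
polynomials $\tau_{ijk}\in R$ of degree $d$, antisymmetric in $i,j,k$, such
that
\begin{equation}\label{adm}
\sum_{i<j<k}\tau_{ijk}\,q_{ijk}\,b_{ijk}=0\quad\text{in }R\otimes\C^6 .
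\end{equation}
We put $J(\tau)=\sum_{i<j<k}\tau_{ijk}\,b_{ijk}$.
\end{definition}

\begin{lemma}\label{beta}
Let $\tau$ be admissible. There are unique linear maps
$\beta_{ij}=-\beta_{ji}:\C^2\to R$, for $i\ne j$, with
\begin{equation}\label{b1}
\beta_{ij}(\alpha_i)=\sum_{k\neq i} l_{ik}\tau_{ijk}.
\end{equation}
For every $i$ they satisfy
\begin{equation}\label{b2}
\sum_{j\ne i} l_{ij}\beta_{ij}=0 .
\end{equation}
\end{lemma}

\pf Equation (\ref{b1}) for the pair $(j,i)$ reads
$\beta_{ij}(\alpha_j)=\sum_k l_{jk}\tau_{ijk}$. Since $\alpha_i,\alpha_j$ is a
basis of $\C^2$, the two equations define $\beta_{ij}$.

The left side of (\ref{b2}) takes $\alpha_i$ to
$\sum_{j,k}l_{ij}l_{ik}\tau_{ijk}=0$. It takes
$(0,1)=(\alpha_j-\alpha_i)/\omega_{ij}$ to
$\sum_{j,k}s_{ij}(l_{jk}-l_{ik})\tau_{ijk}$. Collect the terms $(j,k)$ and
$(k,j)$. Since $\omega_{ij}-\omega_{ik}=-\omega_{jk}$, we have
\[
s_{ij}(l_{jk}-l_{ik})-s_{ik}(l_{jk}-l_{ij})=\omega_{jk}\,q_{ijk}.
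\]
So the sum equals $\sum_{j<k}\omega_{jk}q_{ijk}\tau_{ijk}$, which is the
coefficient of $e_i$ in (\ref{adm}). \epf

\subsection{The associated weight system}

Fix an admissible family $\tau$ of degree $n-2$. A chord diagram $D$ on $T$ has
\emph{type $\alpha$} if it has six circles, in the classes
$\alpha_1,\dots,\alpha_6$, and every chord joins two different circles. The
number of chords is arbitrary for now.

For such a diagram choose a base point on each circle, and lift each circle to
a path in $\R^2$ starting over its base point. The chords meeting the $i$-th
circle are then linearly ordered, by an order we denote $<_i$. If the chord $e$
joins the circles $i$ and $j$, let $h_{ij}(e)\in\Z^2$ be its lifted endpoint on
circle $i$ minus its lifted endpoint on circle $j$. The polynomial
$\beta(e)=\beta_{ij}(h_{ij}(e))$ does not depend on the order of $i$ and $j$.

Introduce a variable $y_e$ for each chord, and set
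\begin{equation}\label{P}
P_D(y)=\sum_e y_e\,\beta(e)+\frac12\sum_{i}\ \sum_{e<_ie'}
y_ey_{e'}\,\tau_{i\,j(e)\,j(e')} .
\end{equation}
Here $j(e)$ is the circle to which $e$ joins circle $i$. In $\beta$ and $\tau$
we substitute for $l_{ij}$ the sum of the $y_e$ over all chords between $i$
and $j$. The polynomial $P_D$ is homogeneous of degree $n$, and setting
$y_e=0$ has the effect of deleting $e$.

\begin{lemma}
The polynomial $P_D$ depends only on the chord diagram $D$.
\end{lemma}

\pf The integer vectors $h_{ij}(e)$ are constant during a homotopy.
Translating the $i$-th lift by $u\in\Z^2$ changes $P_D$ by
$\sum_jl_{ij}\beta_{ij}(u)$, which vanishes by (\ref{b2}).

Now move the $i$-th base point forward past the first chord $e$, which goes to
circle $j$, say. Then $e$ becomes the last chord and $h_{ij}(e)$ increases by
$\alpha_i$. So $P_D$ changes by
$y_e\big(\beta_{ij}(\alpha_i)-\sum_kl_{ik}\tau_{ijk}\big)$, which vanishes by
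(\ref{b1}). \epf

\begin{definition}
For a diagram $D$ with $n$ chords, $w_\tau(D)$ is the coefficient of
$\prod_ey_e$ in $P_D$ if $D$ has type $\alpha$. Otherwise $w_\tau(D)=0$.
\end{definition}

\begin{proposition}
The function $w_\tau$ is a weight system of degree $n$.
\end{proposition}

\pf The relation 1T holds because $w_\tau$ vanishes whenever a chord has both
ends on one circle.

In a 4T relation we may assume that the diagram $D_0$ formed by the $n-2$
common chords has type $\alpha$, since otherwise all terms vanish. Let the arcs
$a,b,c$ lie on the circles $i,j,k$. If $i\neq j$ and $i\neq k$, the polynomials
of the two diagrams in $D_{a;bc}$ differ by $y_{ab}y_{ac}\tau_{ijk}$. Hence
$w_\tau(D_{a;bc})$ is the coefficient of $\prod_{e\in D_0}y_e$ in $\tau_{ijk}$.
If $i=j$ or $i=k$ the same is true, both sides being zero. Since
$\tau_{ijk}=\tau_{jki}$, the relation holds. \epf

\subsection{A special family}

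Divide the indices into $A=\{1,2,3\}$ and $B=\{4,5,6\}$. Call $l_{aj}$
\emph{mixed} if $a\in A$ and $j\in B$. For $z\in\C^6$ put
\[
\psi_\theta(z)=\sum_{j\in B}(t_j-\theta)z_j ,
\]
a polynomial of degree at most one in $\theta$. For $a,a'\in A$ and
$j,j'\in B$ one computes
\begin{equation}\label{psi}
\begin{gathered}
\psi_\theta(b_{123})=\psi_\theta(b_{456})=0,\\
\psi_\theta(b_{aa'j})=\omega_{aa'}(t_j-\theta),\qquad
\psi_\theta(b_{ajj'})=-\omega_{jj'}(t_a-\theta).
\end{gathered}
\end{equation}
The $b_{ijk}$ span the four-dimensional space
$K=\{z:\sum z_i=\sum t_iz_i=0\}$. By (\ref{psi}), $\psi$ maps $K$ onto the
polynomials of degree at most one, and its kernel on $K$ is spanned by
$b_{123}$ and $b_{456}$.

For $J\in R\otimes\C^6$ define
\[
\Phi(J)=\sum_{a\in A}\frac{\partial\,\psi_{t_a}(J)}{\partial l_{a4}}
\bigg|_{\text{mixed variables}\,=\,0}.
\]
This is a polynomial in the six unmixed variables. We will see in section
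\ref{obs} that $\Phi(J(\tau))$ obstructs the integration of $w_\tau$.

\begin{lemma}\label{kill}
For all $f\in R$ and all $i,j,k$ we have $\Phi(f\,q_{ijk}b_{ijk})=0$.
\end{lemma}

\pf For the triples $123$ and $456$ this follows from (\ref{psi}). For the
other triples $q_{ijk}$ vanishes when the mixed variables do, so only its part
linear in those variables matters.

For $q_{aa'j}$ this part is $s_{aa'}(s_{a'j}-s_{aj})$. It contributes only if
$j=4$, and then it contributes a multiple of
\[
\frac{t_4-t_{a'}}{\omega_{a'4}}-\frac{t_4-t_a}{\omega_{a4}}=0 .
\]
For $q_{ajj'}$ the linear part involves only $s_{aj}$ and $s_{aj'}$. So only
the summand $a$ of $\Phi$ contributes, and $\psi_{t_a}(b_{ajj'})=0$. \epf

\begin{proposition}\label{nine}
There is an admissible family $\tau$ of degree $9$ with
\[
\Phi(J(\tau))=\Big(\frac1{\omega_{14}}-\frac1{\omega_{24}}\Big)\,
q_{123}^2\,q_{456}^2 .
\]
\end{proposition}

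\pf Adjoin a variable $\eta$ of degree $2$, and put $Q_{ijk}=q_{ijk}+\eta$. Let
$N$ be the quotient of $R[\eta]\otimes K$ by the graded submodule generated by
the elements $Q_{ijk}b_{ijk}$. Choose $z_0\in K$ with $\psi_\theta(z_0)=1$, and
set
\[
u=Q_{123}^2Q_{456}^2\,(s_{14}-s_{24})\,z_0 .
\]

\emph{Claim:} $\eta u=0$ in $N$.

For distinct $i,j,k,m$ we have
\begin{equation}\label{Q}
Q_{ijm}=s_{ij}(s_{jm}-s_{im})-s_{im}s_{jm}+\eta ,
\end{equation}
and substituting this three times verifies the identity
\begin{multline}\label{id}
(s_{jm}-s_{im})\,Q_{ijk}\\
=(s_{jk}+s_{ki})Q_{ijm}-(s_{ki}+s_{im})Q_{jkm}-(s_{jk}-s_{jm})Q_{kim}.
\end{multline}

For $z\in K$ the class of $Q_{123}Q_{456}\,z$ in $N$ depends only on
$\psi_\theta(z)$, because it vanishes for $z=b_{123}$ and $z=b_{456}$. Let
$\xi_i$ denote this class when $\psi_\theta(z)=t_i-\theta$. By (\ref{psi}),
\[
Q_{aa'j}\,\xi_j=0,\qquad Q_{ajj'}\,\xi_a=0\qquad(a,a'\in A,\ j,j'\in B).
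\]
Put $\zeta_i=Q_{123}Q_{456}\,\xi_i$, and let $N'\subseteq N$ be the submodule
generated by the $\zeta_i$. Any two of them generate $N'$, and $N'$ contains
$Q_{123}^2Q_{456}^2z_0$. Consider the linear forms
\[
d_1=s_{14}-s_{15},\quad d_2=s_{24}-s_{25},\quad
d_4=s_{14}-s_{24},\quad d_5=s_{15}-s_{25}.
\]
Apply (\ref{id}) with $(i,j,k)=(1,2,3)$ and $m=4,5$, and with
$(i,j,k)=(4,5,6)$ and $m=1,2$. This gives $d_m\zeta_m=0$ for $m=1,2,4,5$.
Hence $d_md_{m'}$ kills $N'$ for $m\neq m'$. Since $d_4=d_5+d_1-d_2$, it
follows that $d_4^2$ kills $N'$.

Let $a\in\{1,2\}$. From $Q_{124}\zeta_4=0$, $d_4\zeta_4=0$ and (\ref{Q}) we get
$(s_{a4}^2-\eta)\zeta_4=0$. From $Q_{45a}\zeta_a=0$ and $d_a\zeta_a=0$ we get in
the same way $(s_{a4}^2-\eta)\zeta_a=0$. So $s_{14}^2-\eta$ and $s_{24}^2-\eta$
kill $N'$. Therefore so do
\[
2s_{14}d_4=d_4^2+s_{14}^2-s_{24}^2\qquad\text{and}\qquad
\eta d_4=s_{14}^2d_4-(s_{14}^2-\eta)d_4 .
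\]
This proves the claim.

The element $\eta u$ is homogeneous of degree $11$. So in $R[\eta]\otimes K$ we
can write
\[
\eta u=\sum_{i<j<k}(\tau_{ijk}+\eta\tau'_{ijk}+\cdots)(q_{ijk}+\eta)\,b_{ijk},
\]
where $\tau_{ijk}\in R$ is homogeneous of degree $9$. Extend $\tau$
antisymmetrically. The coefficient of $\eta^0$ shows that $\tau$ is admissible.
The coefficient of $\eta^1$ gives
\[
u|_{\eta=0}=J(\tau)+\sum_{i<j<k}\tau'_{ijk}q_{ijk}b_{ijk}.
\]
By lemma \ref{kill}, $\Phi(J(\tau))=\Phi(u|_{\eta=0})$, and this is the stated
polynomial. \epf

\begin{corollary}\label{family}
For every $n\geq11$ there is an admissible family $\tau$ of degree $n-2$ such
that $w_\tau$ vanishes on disconnected diagrams and the monomial
\[
\mu=l_{12}^{\,n-9}\,l_{23}^2\,l_{45}^2\,l_{56}^2
\]
has nonzero coefficient in $\Phi(J(\tau))$.
\end{corollary}

\pf Multiply the family of proposition \ref{nine} by $l_{12}^{\,n-11}$. Since
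$\omega_{14}\ne\omega_{24}$, the coefficient of $\mu$ is nonzero.

Regard a monomial as a graph on $\{1,\dots,6\}$. Delete from $\tau_{ijk}$ every
monomial whose union with the triangle $ijk$ is disconnected. Each monomial of
$q_{ijk}$ connects $i,j,k$, so this deletes exactly the disconnected monomials
from (\ref{adm}), and the family stays admissible. The coefficient of $\mu$ is
unchanged, since it involves only the connected monomials $\mu\,l_{a4}$. Every
monomial of $P_D$ now connects all six circles, so $w_\tau$ vanishes on
disconnected diagrams. \epf

\section{The obstruction}\label{obs}

\subsection{Linear projections}

For $c\in\R^6$ let $\Gamma_i\subset T$ be the image of the line
$x\mapsto(x,t_ix+c_i)$. It is a simple closed curve in the class $\alpha_i$,
and it meets $\Gamma_j$ in $|\omega_{ij}|$ points. By a \emph{projection}
$\Gamma$ we mean such a system of six curves, or a $C^1$-small perturbation of
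one, without triple points.

A \emph{state} $\epsilon$ assigns a sign to each crossing. It determines a link
$L(\Gamma,\epsilon)$, to which we give the blackboard framing in the framed
theory. For $i<j$, a crossing of $\Gamma_i$ and $\Gamma_j$ is positive exactly
when $\Gamma_i$ passes over $\Gamma_j$.

A function $F$ of the state is a multilinear polynomial in the signs. For a set
$X$ of crossings, $\nabla_XF$ denotes the iterated difference (value at $+1$
minus value at $-1$) in the variables of $X$. If $F$ has degree at most $|X|$,
then $\nabla_XF$ is a constant. In particular, if $F(\epsilon)=f(\epsilon/2)$
for a polynomial $f(y)$ of degree at most $|X|$, then $\nabla_XF$ is the
coefficient of $\prod_{p\in X}y_p$ in $f$.

Let $\tau$ be admissible of degree $n-2$. Let $D(\Gamma,X)$ be the diagram with
a chord at each crossing of $X$, and $D(\Gamma)$ the diagram with a chord at
every crossing. Put
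\[
V_\Gamma(\epsilon)=P_{D(\Gamma)}(\epsilon/2).
\]
Then $\nabla_XV_\Gamma=w_\tau(D(\Gamma,X))$ whenever $|X|=n$.

Assume now that $w_\tau$ is the symbol of an invariant $v$ of framed or
unframed links. Define
\[
U_\Gamma(\epsilon)=V_\Gamma(\epsilon)-\tfrac12\Big(v\big(L(\Gamma,\epsilon)\big)
+(-1)^nv\big(L(\Gamma,-\epsilon)\big)\Big).
\]
All $n$-fold differences of $U_\Gamma$ vanish, so it has degree at most $n-1$.
Moreover $U_\Gamma(-\epsilon)=(-1)^nU_\Gamma(\epsilon)$, so it has degree at most
$n-2$. Thus for $|X|=n-2$ we obtain a number
\[
\sigma(\Gamma,X)=\nabla_XU_\Gamma .
\]
It does not change when the pair $(\Gamma,X)$ is moved by an isotopy of $T$.

\subsection{Triple points}

Let $i<j<k$. Suppose $\Gamma^+$ is obtained from $\Gamma^-$ by pushing
$\Gamma_j$ upwards, that is, in the direction $(0,1)$, across a crossing of
$\Gamma_i$ and $\Gamma_k$. We call this a positive move of type $ijk$. The
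crossings of the two projections correspond naturally. The three crossings
involved in the move are denoted $ij$, $ik$ and $jk$.

For a set $X$ of crossings, let $\partial^X$ be the product of the derivatives
$\partial/\partial l_{rs}$, with one factor for each crossing of $\Gamma_r$ and
$\Gamma_s$ that lies in $X$.

\begin{lemma}\label{jump}
For $|X|=n-2$ write
\[
\sigma(\Gamma^+,X)-\sigma(\Gamma^-,X)=\tfrac14\,\partial^X\tau_{ijk}+E(X).
\]
\begin{enumerate}
\item If $X$ contains at most one of $ij,ik,jk$, then $E(X)=0$.
\item If $X'$ consists of $n-4$ crossings other than $ij,ik,jk$, then
\[
E(X'\cup\{ij,ik\})+E(X'\cup\{ij,jk\})=0 .
\]
\end{enumerate}
\end{lemma}

\pf In the direction of increasing $x$, the three crossings occur in the order
$jk,ik,ij$ in $\Gamma^-$ and in the order $ij,ik,jk$ in $\Gamma^+$. Choose base
points away from the move. Then only three terms of (\ref{P}) change, and
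\[
V_{\Gamma^+}-V_{\Gamma^-}=\tfrac14\,\tau_{ijk}\cdot
(\epsilon_{ij}\epsilon_{ik}-\epsilon_{ij}\epsilon_{jk}+\epsilon_{ik}\epsilon_{jk}),
\]
where $\tau_{ijk}$ is evaluated at $y=\epsilon/2$.

Call a state cyclic if
$(\epsilon_{ij},\epsilon_{ik},\epsilon_{jk})=\pm(1,-1,1)$. These are the states
in which none of the three strands lies above the other two. In a noncyclic
state the last factor above equals $1$. Also, in a noncyclic state the move is a
third Reidemeister move, both for $\epsilon$ and for $-\epsilon$. Hence
\[
G=U_{\Gamma^+}-U_{\Gamma^-}-\tfrac14\tau_{ijk}
\]
vanishes on noncyclic states. It has degree at most $n-2$, and
$E(X)=\nabla_XG$. This constant may be computed with any choice of signs
outside $X$.

In case 1, two of the three crossings lie outside $X$. We choose their signs so
that no cyclic state occurs, and get $E(X)=0$.

In case 2, fix the signs outside $X'\cup\{ij,ik,jk\}$, and let $\kappa$ be the
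value of $\nabla_{X'}G$ at $(1,-1,1)$. Computing with $\epsilon_{jk}=1$ gives
$E(X'\cup\{ij,ik\})=-\kappa$. Computing with $\epsilon_{ik}=-1$ gives
$E(X'\cup\{ij,jk\})=\kappa$. \epf

\begin{lemma}\label{count}
Let $c$ run along a segment from $c^0$ to $c^0+\delta$, where $\delta\in\Z^6$
and $c^0$ gives no triple point. The number of moves of type $ijk$, counted
with signs, is $-\langle\delta,b_{ijk}\rangle$, where
$\langle\ ,\ \rangle$ is the standard pairing.
\end{lemma}

\pf Follow one of the $\omega_{ik}$ crossings of $\Gamma_i$ and $\Gamma_k$. Its
$x$-coordinate changes by $(\delta_i-\delta_k)/\omega_{ik}$. The height of
$\Gamma_j$ above it therefore changes by
\[
\omega_{ij}\,\frac{\delta_i-\delta_k}{\omega_{ik}}+\delta_j-\delta_i
=-\frac{\langle\delta,b_{ijk}\rangle}{\omega_{ik}} .
\]
A move occurs each time one of these heights passes through an integer. At the
end of the path the fractional parts of the heights have only been permuted.
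So the signed number of moves is the sum of the $\omega_{ik}$ changes of
height. \epf

\subsection{Sliding one half of a link over the other}

\begin{proposition}\label{relation}
Suppose $w_\tau$ is integrable, for framed or for unframed links. Let
$\mu=\prod_{i<j}l_{ij}^{\,m_{ij}}$ be a monomial of degree $n-3$ in the unmixed
variables, with $m_{ij}\le\omega_{ij}$. Then the coefficient of $\mu$ in
$\Phi(J(\tau))$ is zero.
\end{proposition}

\pf Start with a projection consisting of straight lines. An $A$-crossing is a
crossing of two curves with indices in $A$, and similarly for $B$. Let $X_0$ be
a set of $A$- and $B$-crossings containing exactly $m_{ij}$ crossings of
$\Gamma_i$ and $\Gamma_j$.

Choose a point $o\in\Gamma_4$ which is not a $B$-crossing, such that
\begin{equation}\label{generic}
p\pm(p'-o)\notin\Gamma_1\cup\Gamma_2\cup\Gamma_3
\end{equation}
for every $A$-crossing $p$ and every $B$-crossing $p'$. This excludes only
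finitely many points $o$. For $r\in T$ let $\Gamma(r)$ be obtained by
translating $\Gamma_4,\Gamma_5,\Gamma_6$, together with their crossings, by
$r-o$.

Fix $a\in A$ and let $r$ run once around $\Gamma_a$ in the positive direction.
The point $r$ is always an intersection point of $\Gamma_a$ with the translated
$\Gamma_4$. We follow the number
\[
\sigma\big(\Gamma(r),X_0\cup\{r\}\big).
\]
At the end of the loop the projection and all marked crossings are back in
place, so the total change of this number is zero.

By (\ref{generic}), an $A$-crossing never meets a $B$-crossing, and triple
points occur only at finitely many moments. Simultaneous triple points lie in
disjoint discs, and we perform the corresponding moves one at a time. Along the
loop, $c_j$ changes by $t_a-t_j$ for $j\in B$ and is constant for $j\in A$. By
lemma \ref{count}, the signed number of moves of type $ijk$ is
$\psi_{t_a}(b_{ijk})$. Add up the jumps given by lemma \ref{jump} over the
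three loops $a=1,2,3$. The result is
\begin{equation}\label{total}
0=\frac14\sum_{a\in A}\ \sum_{i<j<k}\psi_{t_a}(b_{ijk})\,
\partial^{X_0}\frac{\partial\tau_{ijk}}{\partial l_{a4}}\ +\ \sum\pm E .
\end{equation}
The first sum equals $\frac14\partial^{X_0}\Phi(J(\tau))$, a nonzero multiple of
the coefficient of $\mu$. It remains to show that the terms $E$ cancel.

The three crossings of a move include exactly one $A$- or $B$-crossing. So by
lemma \ref{jump}(1), a nonzero term $E$ requires that this crossing lies in
$X_0$ and that $r$ is one of the other two. Since $o$ is not a $B$-crossing,
this happens only when $r$ passes through an $A$-crossing $p\in X_0$. Say $p$
lies on $\Gamma_a$ and $\Gamma_{a'}$, with $a<a'$. Then $r$ passes through $p$
once in loop $a$ and once in loop $a'$.

By (\ref{generic}), every triple point of $\Gamma(p)$ consists of an
$A$-crossing and one of the three moving curves. In both loops these three
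curves move downwards, because $t_a,t_{a'}<t_4$. So the two loops cross all the
triple points of $\Gamma(p)$ in the same direction, and we may use the same
sequence of moves for both. The move at $p$ has type $aa'4$. Its marked
crossings are $\{aa',a4\}$ in loop $a$ and $\{aa',a'4\}$ in loop $a'$. The other
marked crossings are $X_0\setminus\{p\}$ in both cases. By lemma \ref{jump}(2)
the two terms $E$ cancel. \epf

\begin{theorem}\label{torus}
Let $n\ge11$, and suppose that $t_2-t_1\geq n-9$ and that $t_3-t_2$, $t_5-t_4$
and $t_6-t_5$ are at least $2$. Then the weight system $w_\tau$ of corollary
\ref{family} is not the symbol of any invariant of framed or unframed links in
$T\times[0,1]$.

In particular there is no universal Vassiliev invariant for the torus, and the
Poisson homomorphism $\lambda:ch(T)\to L_{Gr}(T)$ is not injective.
\end{theorem}

\pf The monomial $\mu$ of corollary \ref{family} satisfies the hypotheses of
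proposition \ref{relation}, and its coefficient in $\Phi(J(\tau))$ is nonzero.
\epf

For example, $(t_1,\dots,t_6)=(0,2,4,5,7,9)$ gives a nonintegrable weight system
of degree $11$.

\begin{remark}
The preprint \cite{AM} includes the torus, so its main theorem cannot hold as
stated. The difficulty seems to lie in the two faces of configuration space
where a trivalent vertex reaches $\Sigma\times\{0\}$ or $\Sigma\times\{1\}$.
Their contributions are asserted to cancel. But in passing from one face to the
other, both the orientation and the signs of three propagators are reversed,
which suggests that they add. Nothing in this paper depends on this diagnosis.
\end{remark}

\subsection{Manifolds with an incompressible torus}

\begin{theorem}\label{toroidal}
Let $M$ be an oriented 3-manifold containing an embedded torus $T$ such that
$\pi_1(T)\to\pi_1(M)$ is injective. Then for every $n\geq11$ the kernel of
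\[
\lambda:ch^{(n)}(M)\to L_n(M)/L_{n+1}(M)
\]
is infinite dimensional. This applies to $T\times[0,1]$ and to the exterior of
every nontrivial knot in $S^3$.
\end{theorem}

\pf For each integer $k>n$, choose $t_1=0$ and successive differences
$(n,2,1,2,k)$. Let $\alpha^k$ be the resulting set of six classes, and $w_k$ the
weight system of theorem \ref{torus}. The set $\alpha^k$ generates $\Z^2$,
because one difference is $1$. An automorphism of $\Z^2$ taking $\alpha^k$ to
$\alpha^{k'}$ acts on the line $\{(1,t)\}$ by $t\mapsto\pm t+\text{const}$, so it
preserves or reverses the sequence of differences. Hence $k=k'$ and the
automorphism is the identity.

Suppose a diagram $D$ in $M$ is homotopic to a connected diagram $D'$ on $T$
whose six circles represent $\alpha^k$. Then $k$ and $D'$ are determined by $D$.
Indeed, two choices give surjections $\pi_1(D)\to\pi_1(T)$ which are conjugate in
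$\pi_1(M)$. The conjugating element normalizes $\pi_1(T)$ and takes one set of
classes to the other. It therefore acts trivially on $\pi_1(T)$, and the two
surjections are equal.

Define $w_k^M(D)=w_k(D')$ for such $D$, and let $w^M_k$ vanish on all other
diagrams. The four diagrams in a 4T relation are obtained from one graph with a
triple point by homotopy equivalences. So either none of them is of the above
form, or they come from a 4T relation on $T$. The relation 1T is clear. Thus
$w_k^M$ is a weight system.

Suppose a finite sum $\sum_k a_kw_k^M$ is the symbol of an invariant. Restrict
this invariant to links in a collar $T\times[0,1]$ whose components represent
$\alpha^k$, and extend it by zero to all other links in the collar. Since $w_k$
vanishes on disconnected diagrams, the result has symbol $a_kw_k$. By theorem
\ref{torus}, $a_k=0$. Hence the $w_k^M$ restrict to linearly independent forms
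on $\ker\lambda$. \epf

\section{Quantization for closed surfaces}

From now on $\Sigma$ is a closed connected oriented surface of genus $g\geq1$,
with a flat or hyperbolic metric, and links are unframed.

\subsection{Filling diagrams}

A connected diagram $D$ on a surface \emph{carries} the image of $\pi_1(D)$ in
the fundamental group of the surface. This subgroup is defined up to
conjugation. The four diagrams in a 4T relation have the same number of
connected components, and corresponding components carry the same subgroups.
So the space of chord diagrams is a direct sum according to these data.

\begin{definition}
A chord diagram on $\Sigma$ is \emph{filling} if one of its connected components
carries a subgroup of finite index in $\pi_1(\Sigma)$. Let
$\mathcal F\subset ch(\Sigma)$ be the span of the filling diagrams. Let
$L^{\mathcal F}\subset L(\Sigma)$ be the span of the $\nabla S$ with $D(S)$
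filling.
\end{definition}

Stacking a link on either side of $S$ leaves a filling component of $D(S)$
intact. Hence $L^{\mathcal F}$ is a two-sided ideal.

We use the main theorem of \cite{AMR2}, reduced modulo 1T (see also
\cite{Lie}): a compact oriented surface with nonempty boundary has a universal
Vassiliev invariant $Z$. It is computed by cutting the surface into squares and
hexagons and applying the combinatorial Kontsevich integral in each square.
That integral takes tangles placed side by side to diagrams placed side by
side. Consequently
\begin{equation}\label{mult}
Z(L'\cup L'')=Z(L')\,Z(L'')
\end{equation}
in each of the following two cases.
\begin{enumerate}
\item The link $L'$ lies in a ball disjoint from $L''$. In this case $Z(L')$ is
a series of diagrams contained in a disc.
\item The surface is an annulus, and a core circle separates the projections of
$L'$ and $L''$.
\end{enumerate}

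\subsection{Invariants from coverings}

\begin{proposition}\label{cH}
Let $H\subset\pi_1(\Sigma)$ be finitely generated and of infinite index. There is
an invariant $c_H$ of nonempty links, with values in $\prod_nch^{(n)}(\Sigma)$,
which has the following properties for every singular link $S$ with $n$ double
points.
\begin{enumerate}
\item If $D(S)$ is filling, then $c_H(\nabla S)=0$.
\item The series $c_H(\nabla S)$ has no terms of degree less than $n$. Its term of
degree $n$ is $D(S)$ if $D(S)$ is connected and carries $H$, and is zero
otherwise.
\end{enumerate}
\end{proposition}

\pf Let $\rho:\Sigma_H\to\Sigma$ be the covering corresponding to $H$, and
$\Delta$ its deck group. The surface $\Sigma_H$ is the interior of a compact
surface with nonempty boundary, so it has a universal invariant $Z$ as above.
Let $z$ be the part of $Z$ consisting of connected diagrams which carry all of
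$\pi_1(\Sigma_H)$. Then $z$ vanishes on the links in (\ref{mult}) when $L'$ and
$L''$ are both nonempty. If $H\neq1$, it also vanishes on links contained in a
ball.

A \emph{lift} of a link $L$ is a link $\tilde L$ in $\Sigma_H\times[0,1]$ which is
mapped homeomorphically onto $L$. The projections of all lifts of $L$ have the
same length $\ell$. Note that the sublink over a connected component of the
projection of $\tilde L$ can be moved vertically, independently of the rest. So
if that component lies in a disc, the sublink lies in a ball disjoint from the
rest. We distinguish two cases.

\emph{Case 1: $g\geq2$ and $H\neq1$.} Then $\Sigma_H$ consists of a compact convex
core and finitely many funnels. The group $\Delta$ preserves the core, so it is
finite. If the projection of $\tilde L$ contains a point of injectivity radius
greater than $\ell$, then its component through that point lies in a disc, and
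$z(\tilde L)=0$. All other lifts lie in a fixed compact set, so there are
finitely many of them. Put
\[
\bar z(\tilde L)=\frac1{|\Delta|}\sum_{\delta\in\Delta}\rho_*z(\delta\tilde L).
\]

\emph{Case 2: $g=1$ or $H=1$.} Then $\Sigma_H$ is a plane or a flat cylinder
$S^1\times\R$. The group $\Delta$ acts cocompactly, by diffeomorphisms isotopic
to the identity. Hence $\bar z=\rho_*z$ is $\Delta$-invariant. In the plane,
$z(\tilde L)\neq0$ forces the projection of $\tilde L$ to be connected. In the
cylinder it forces the image of $\tilde L$ in $\R$ to be connected. In both
cases the diameter of the projection is bounded in terms of $\ell$. So $\bar z$
is nonzero on only finitely many $\Delta$-orbits of lifts.

In either case define
\[
c_H(L)=\sum_{\Delta\text{-orbits of lifts }\tilde L}\bar z(\tilde L).
\]
The sum is finite, and it is an invariant because isotopies lift.

The lifts of each resolution of $S$ correspond to the lifts of the immersed
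circles of $S$. Consider a lift in which the two branches of some double point
go to different sheets. Switching that crossing is an isotopy of the lifted
link, so this lift contributes zero to $c_H(\nabla S)$. The remaining lifts are
the lifts of the diagram $D(S)$.

If $D(S)$ is filling there are no such lifts, since $H$ has infinite index. This
proves 1. In general each such lift contributes only in degrees $\geq n$. It
contributes $D(S)$ in degree $n$ if the lifted diagram is connected and carries
$\pi_1(\Sigma_H)$, and nothing in degree $n$ otherwise. Lifts of the first kind
exist exactly when $D(S)$ is connected and carries $H$, and then they form a
single $\Delta$-orbit. This proves 2. \epf

\subsection{The star product}

\begin{theorem}\label{positive}
Let $\Sigma$ be a closed oriented surface of genus $g\geq1$. Then $\mathcal F$ is a
Poisson ideal, and $\lambda$ induces an isomorphism of graded Poisson algebras
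\[
ch(\Sigma)/\mathcal F\ \cong\ \big(L(\Sigma)/L^{\mathcal F}\big)_{Gr}.
\]
Consequently there is a universal Vassiliev invariant with values in the
completion of $ch(\Sigma)/\mathcal F$, and stacking of links defines a
deformation quantization of $ch(\Sigma)/\mathcal F$.
\end{theorem}

\pf The map $ch(\Sigma)\to(L(\Sigma)/L^{\mathcal F})_{Gr}$ is a surjective Poisson
homomorphism, and its kernel contains $\mathcal F$. Let $x=\sum a_iD(S_i)$ be an
element of the kernel of degree $n$, where no $D(S_i)$ is filling. We must show
that $x=0$. By assumption,
\[
\sum a_i\nabla S_i\in L_{n+1}(\Sigma)+L^{\mathcal F}.
\]

Let $c=\sum_Hc_H$, where $H$ runs over the finitely many conjugacy classes of
subgroups carried by components of the $D(S_i)$. Define
\[
Y(L)=\sum_{L=L^1\sqcup\dots\sqcup L^m}c(L^1)\cdots c(L^m),
\]
summing over all unordered partitions of $L$ into nonempty sublinks. In
$Y(\nabla S)$, a partition which separates the two branches of a double point
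contributes zero. Any other partition contributes
$c(\nabla S^1)\cdots c(\nabla S^m)$.

By proposition \ref{cH}, $Y$ vanishes on $L^{\mathcal F}$, and it maps
$L_{n+1}(\Sigma)$ to degrees greater than $n$. The term of degree $n$ in
$Y(\nabla S_i)$ comes only from the partition into the connected components of
$D(S_i)$, and it equals $D(S_i)$. Applying $Y$ to $\sum a_i\nabla S_i$ therefore
gives $x=0$. This proves the isomorphism. Being the kernel of a Poisson
homomorphism, $\mathcal F$ is a Poisson ideal.

Now choose a linear complement to each step of the filtration of
$L(\Sigma)/L^{\mathcal F}$ in the preceding step. This gives a filtered linear
isomorphism $\Lambda$ from the completion of $L(\Sigma)/L^{\mathcal F}$ to the
completion of $ch(\Sigma)/\mathcal F$, whose associated graded map is the inverse
of the isomorphism above. It is the required universal invariant.

By \cite[section 4.2]{AMR2}, a filtered linear isomorphism from a filtered
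algebra to the completion of a graded Poisson algebra, whose associated graded
map is a Poisson isomorphism, defines a star product. For homogeneous $x_1$ and
$x_2$ it is
\[
x_1*x_2=\sum_{i\geq0}h^i\,\Big(\Lambda\big(\Lambda^{-1}x_1\cdot
\Lambda^{-1}x_2\big)\Big)^{(\deg x_1+\deg x_2+i)},
\]
where the superscript denotes the homogeneous part of that degree. \epf

\begin{corollary}
The kernel of $\lambda:ch(\Sigma)\to L_{Gr}(\Sigma)$ is contained in $\mathcal F$.
Every weight system of degree at most $2g-2$ is integrable.
\end{corollary}

\pf The first statement follows from the theorem. The fundamental group of a
connected diagram with $n$ chords is free of rank $n+1$, while a subgroup of
finite index in $\pi_1(\Sigma)$ needs at least $2g$ generators. So $\mathcal F$ is
zero in degrees $n\leq2g-2$. \epf

\begin{remark}
By theorem \ref{torus}, the ideal $\mathcal F$ in theorem \ref{positive} cannot
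be replaced by zero when $g=1$. Proposition \ref{relation} uses the translations
of the torus, and it gives no information for $g\geq2$. In that case the
injectivity of $\lambda$ in degrees $\geq 2g-1$ is left open. We also do not know
whether $11$ is the least degree in which $\lambda$ fails to be injective for the
torus, or whether it fails already for knots.
\end{remark}

\end{document}
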